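\documentclass[11pt,reqno]{amsart}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\one}{\mathbf 1}
\newcommand{\var}{{\rm var}}
\newcommand{\nt}[1]{[\![#1]\!]}

\begin{document}

\title[Propagation of chaos with singular interactions]{Propagation of chaos with singular interactions in the critical range and beyond}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $N$ Brownian particles in $\mathbb R^d$ that interact, in the mean field scaling, through a form-bounded kernel $K$. Nothing is assumed about the divergence, symmetry or gradient structure of $K$. For form-bounds $\delta<4$ we show that the relative entropy on the path space of $k$ particles, with respect to $k$ independent McKean--Vlasov processes, is $O(k^2/N^2)$. This is the optimal rate known for bounded kernels. The proof starts from an $L^p$ estimate with exponent adapted to $\delta$ and improves it by truncating conditional densities.

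For larger $\delta$ the particles can collapse. We show that, as long as the limit density stays bounded, collapse has exponentially small probability and chaos propagates at rate $k/N$ in total variation. This covers the attracting logarithmic gas of any strength in dimensions $d\ge3$. With a weaker rate, we obtain propagation of chaos for every $K\in L^2+L^\infty$.
\end{abstract}

\maketitle

\section{Introduction}

\textbf{1.~}How singular, and how strong, can a kernel $K:\mathbb R^d\to\mathbb R^d$ be if the particles
\begin{equation}
\label{ps}
dX^i_t=\frac1{N-1}\sum_{j\ne i}K(X^i_t-X^j_t)\,dt+\sqrt2\,dB^i_t,\qquad 1\le i\le N,
\end{equation}
started independently from a density $\rho_0$, are to behave like independent copies of
\begin{equation}
\label{mv}
dY_t=(K*\rho_t)(Y_t)\,dt+\sqrt2\,dB_t,\qquad {\rm Law}(Y_t)=\rho_t\,dx,
\end{equation}
with the same error as for bounded $K$? For regular kernels this behaviour, called propagation of chaos, is classical \cite{Sz}. The size of the error was found by Lacker \cite{La}: for bounded or Lipschitz $K$, the relative entropy of $k$ particles with respect to $k$ copies of $Y$ is $O(k^2/N^2)$.

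The model singular kernel is that of the attracting logarithmic gas,
\begin{equation}
\label{log}
K(x)=-\lambda|x|^{-2}x,\qquad \lambda>0.
\end{equation}
It scales like the noise, so the value of $\lambda$ matters. If $\lambda\ge2d$, then the particles collapse with positive probability in every time interval, although \eqref{mv} has a bounded solution for a while. We work with the following class.

\begin{definition}
A Borel vector field $K$ is form-bounded, written $K\in\mathbf F_\delta$, if there is a constant $c(\delta)$ such that
\[
\|K\varphi\|_2^2\le\delta\|\nabla\varphi\|_2^2+c(\delta)\|\varphi\|_2^2\qquad\text{for all }\varphi\in W^{1,2}.
\]
\end{definition}

Let $d\ge3$. By Hardy's inequality, every kernel with $|K(x)|\le\lambda|x|^{-1}$ is in $\mathbf F_\delta$ with $\delta=4\lambda^2(d-2)^{-2}$. Kernels in weak $L^d$, or in the scaling-invariant Morrey class $M_{2+\varepsilon}$, are also form-bounded \cite{F}. Their singular sets can be dense.

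\medskip

\textbf{2.~}The earlier results known to us fall into three groups.

\smallskip

(a) \textit{Kernels without structure.} Girsanov's transform gives propagation of chaos for $K\in L^p$, $p>d$, and for related classes \cite{HRZ,HHMT,To}; see also \cite{Ca}. Han \cite{Ha} adapted Lacker's method to such $L^p$ kernels. In these classes $\delta$ can be taken arbitrarily small, which excludes \eqref{log}.

\smallskip

(b) \textit{Kernels with structure.} Jabin and Wang \cite{JW} obtained the entropy bound $O(k/N)$ for $K$ and ${\rm div}\,K$ in $W^{-1,\infty}$. S.\,Wang \cite{W} reached the order $N^{-2}$ for divergence-free kernels in $W^{-1,\infty}$, at high temperature or for short times. For \eqref{log} on the torus, Bresch, Jabin and Wang \cite{BJW} proved an algebraic rate below the threshold $\lambda=2d$, using the gradient structure; see also \cite{CRS}. The duality method of Bresch, Duerinckx and Jabin \cite{BDJ} covers square integrable kernels, even without noise, and \cite{DJ} contains correlation estimates for such kernels. For first order systems the duality method also needs square integrability of ${\rm div}\,K$ and regularity of $\rho$.

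\smallskip

(c) \textit{Fixed $N$.} For form-bounded kernels, system \eqref{ps} is solvable under conditions on $\delta$ that do not degenerate as $N\to\infty$ \cite{Ki,KiV}. For the planar Keller--Segel particles see \cite{FJ,Ta}.

\smallskip

To our knowledge, this leaves two questions open. Does Lacker's rate hold for general kernels with critical singularities? Does it survive when the attraction is strong enough to make the particles collapse?

\medskip

\textbf{3.~}We answer both questions for form-bounded kernels. In brief:

\begin{theorem*}
Let $K\in L^2+L^\infty$, and let $\rho$ be bounded on $[0,T]\times\mathbb R^d$.

\smallskip

Theorem \ref{thm1}: If $K\in\mathbf F_\delta$ with $\delta<4$, then Lacker's bound $O(k^2/N^2)$ holds on the path space.

\smallskip

Theorem \ref{thm2}: If $K\in\mathbf F_\delta$ with any $\delta<\infty$, then the particle system exists on $[0,T]$ with probability at least $1-Ce^{-cN}$, and chaos propagates at rate $k/N$ in total variation.

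\smallskip

Theorem \ref{thm3}: With no further assumption on $K$, the particle system exists on $[0,T]$ with probability tending to $1$, and chaos propagates in total variation.
\end{theorem*}

Our starting point is the idea of Kinzebulatov and Sem\"enov \cite{KiS_feller,KiS_sharp} that the exponent of an $L^p$ estimate should be fitted to the magnitude of the drift. They run De Giorgi's method for the backward equation in $L^q$, $q>2/(2-\sqrt\delta)$, and so construct a Feller semigroup for all $\delta<4$. At $\delta=4$ they replace powers by an exponential gauge. This condition on $\delta$ does not involve the dimension, so it can be used in $\mathbb R^{dN}$, as was done in \cite{Ki}.

We also borrow the hierarchy of path space entropies from \cite{La}. The idea of absorbing a singular term of the next level of the hierarchy, and of summing the hierarchy with polynomial weights, is from \cite{W}, where the absorption requires a small kernel. Exponential integrability is used in place of boundedness of $K$ in \cite{Ha,HHMT}. Conditioning on an event, to turn an entropy bound into a tail bound, is Marton's device \cite{Ma}. The new step is Proposition \ref{prop_trunc}, which removes the need for smallness.

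\medskip

\textbf{4.~}The following calculation, for smooth bounded $K$, shows the role of the exponent. The drift $\mathbf b$ of \eqref{ps} is a vector field on $\mathbb R^{dN}$. By Jensen's inequality it has the same form-bound $\delta$ as $K$, with constant $Nc(\delta)$. Let $F_t$ be the joint density of the particles and $\varphi=F^{p/2}$. The forward equation gives
\[
\frac1p\frac{d}{dt}\|\varphi\|_2^2+\frac{4(p-1)}{p^2}\|\nabla\varphi\|_2^2=\frac{2(p-1)}p\int\varphi\,\mathbf b\cdot\nabla\varphi .
\]
The right-hand side can be absorbed if $1<p<2/\sqrt\delta$, which is the dual form of the condition on $q$ above. So for $\delta<4$ we get $\|F_t\|_p\le e^{CNt}\|F_0\|_p$.

A bound of size $e^{CN}$ says nothing about chaos by itself. It does allow us to discard events whose probability for independent particles is $e^{-AN}$ with $A$ large. One such event is that more than a fraction $\theta$ of the particles lie in a given set of very small measure. Off this event, the Cauchy--Schwarz inequality shows that the force exerted by the particles in that set has form-bound $\theta\delta$ instead of $\delta$. We choose the set, in De Giorgi's manner, as a high superlevel set of a conditional density. For $\delta\ge4$ we produce the initial $L^p$ bound by stopping, and then show that the stopping is almost never needed.

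\subsection*{Notations}
Put $\mathcal C=C([0,T],\mathbb R^d)$. The coordinate process on $\mathcal C^N$ is $(X^1,\dots,X^N)$, and $\F^k_t=\sigma(X^i_s\mid i\le k,\ s\le t)$. For a measure $R$ on $\mathcal C^N$, its marginal on the first $k$ paths is $R^k$. We write $H(\cdot|\cdot)$ for relative entropy and $\|\cdot\|_\var$ for the total variation norm. An event or a random variable is called symmetric if it is invariant under permutations of the particles.

\section{Entropic chaos in regime $\delta<4$}

Throughout the paper $K$ is Borel and $K\in L^2+L^\infty$. We fix $m$ such that $K\one_{|K|>m}\in L^2$. We also fix a weak solution $Y$ of \eqref{mv} on $[0,T]$ with
\[
\sup_{t\le T}\|\rho_t\|_\infty<\infty .
\]
Since $\|K*f\|_\infty\le C(\|f\|_1+\|f\|_\infty)$, the usual contraction argument provides such a solution for every bounded $\rho_0$ and every $T$ less than a maximal time $T_*>0$.

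Constants are called \textit{generic} if they depend only on $d$, $T$, $m$, $\|K\one_{|K|>m}\|_2$, $\sup_t\|\rho_t\|_\infty$ and, when $K\in\mathbf F_\delta$, on $\delta$ and $c(\delta)$. Put $b_t=K*\rho_t$. There is a generic $\sigma$ such that
\begin{equation}
\label{sigma}
\int|K(x-y)|^2\rho_t(y)\,dy\le\sigma^2,\qquad |b_t(x)|\le\sigma\qquad\text{for all }t,x.
\end{equation}

Let $\mu$ be the law of $Y$ on $\mathcal C$, and let $Q=\mu^{\otimes N}$. Under $Q$ we have $dX^i=b_t(X^i)dt+\sqrt2\,dW^i$ with independent Brownian motions $W^i$. Set
\[
\xi^{ij}_t=K(X^i_t-X^j_t)-b_t(X^i_t),\qquad \eta^i_t=\frac1{N-1}\sum_{j\ne i}\xi^{ij}_t,\qquad
\mathcal E_t=\int_0^t\sum_{i=1}^N|\eta^i_s|^2ds .
\]
By \eqref{sigma}, $\mathcal E_T<\infty$ $Q$-a.s. So we can define
\[
M_t=\frac1{\sqrt2}\sum_i\int_0^t\eta^i_s\cdot dW^i_s,\qquad Z_t=\exp\Big(M_t-\frac14\mathcal E_t\Big),\qquad P_N:=Z_TQ .
\]
Note that $\langle M\rangle=\mathcal E/2$.

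We call $P_N$ the law of the particle system. By Girsanov's theorem \cite[Ch.\,7]{LS}, it is the law of the solution of \eqref{ps} restricted to the event that the energy $\mathcal E$ has not blown up by time $T$. Its missing mass $1-P_N(\mathcal C^N)$ is the probability of blow-up. Every weak solution on $[0,T]$ with $\mathcal E_T<\infty$ a.s.\ has law $P_N$. If $d\ge2$ and $K$ is bounded outside every neighbourhood of the origin, then blow-up means a collision of particles.

\begin{theorem}[1st Main Result]
\label{thm1}
Let $K\in\mathbf F_\delta$ with $\delta<4$. There are generic constants $N_0$ and $C$ such that the following hold for $N\ge N_0$.

\smallskip

{\rm(\textit{i})} $P_N$ is a probability measure.

\smallskip

{\rm(\textit{ii})} For all $1\le k\le N$,
\[
H(P_N^k\,|\,\mu^{\otimes k})\le C\,\frac{k^2}{N^2}.
\]
\end{theorem}

\begin{remarks}
1.~The content of the theorem is (\textit{ii}); weak existence for $\delta<4$ is in \cite{Ki}. The order $k^2/N^2$ cannot be improved even for regular kernels \cite{HR,La}. No moments, lower bounds or derivatives of $\rho$ are needed.

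\smallskip

2.~Some restriction on $\delta$ is necessary, by a well-known calculation \cite{FJ,KiV}. Take the kernel \eqref{log} and let $\bar X$ be the centre of mass. If $P_N$ were a probability measure, then by It\^o's formula $\frac12\sum_i|X^i-\bar X|^2$ would be a squared Bessel process of dimension $d(N-1)-\lambda N/2$ on $[0,T]$. For $\lambda\ge2d$ this dimension is negative, and no such non-negative process exists. We do not claim that $4$ is the best constant in Theorem \ref{thm1}.
\end{remarks}

\section{Chaos in total variation for arbitrary $\delta$}

We now drop the restriction on $\delta$. Blow-up can then occur, so we measure the error in total variation.

\begin{theorem}[2nd Main Result]
\label{thm2}
Let $K\in\mathbf F_\delta$ with $\delta<\infty$. There are generic constants $C$ and $c>0$ such that the following hold for all $N\ge2$.

\smallskip

{\rm(\textit{i})} $1-P_N(\mathcal C^N)\le Ce^{-cN}$.

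\smallskip

{\rm(\textit{ii})} For all $1\le k\le N$,
\[
\|P_N^k-\mu^{\otimes k}\|_\var\le C\,\frac kN .
\]

{\rm(\textit{iii})} For every Borel $f:\mathcal C\to[-1,1]$ and $0<r\le2$,
\[
P_N\Big(\Big|\frac1N\sum_if(X^i)-\int f\,d\mu\Big|>r\Big)\le Ce^{-cNr^2}.
\]
\end{theorem}

In dimensions $d\ge3$ the theorem applies to \eqref{log} for every $\lambda$ and every $T<T_*$. It applies equally to $A(x)|x|^{-2}x$, where $A$ is any bounded measurable matrix field. The planar Keller--Segel kernel is not locally square integrable and is not covered.

\subsection{An extension of Theorem \ref{thm2}}
At the cost of the sharp rate, form-boundedness can be dropped. Put
\[
\varepsilon_N=\|K\one_{|K|>(N-1)^{1/4}}\|_2^2+N^{-1/2},
\]
so that $\varepsilon_N\to0$ as $N\to\infty$.

\begin{theorem}
\label{thm3}
For every $K\in L^2+L^\infty$ there are generic constants $C$ and $c>0$ such that, for $N\ge2$ and $1\le k\le N$,
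\[
1-P_N(\mathcal C^N)\le C\varepsilon_N^{\,c},\qquad
\|P_N^k-\mu^{\otimes k}\|_\var\le C\sqrt{k/N}+C\varepsilon_N^{\,c}.
\]
\end{theorem}

If $K\one_{|K|>m}\in L^p$ for some $p>2$, then the rate is a power of $N$. This includes the attracting Riesz kernels $-|x|^{-s-1}x$ for all $0<s<d/2$, with no cut-off. Their divergence is locally square integrable only for $s<d/2-1$.

\section{Proof of Theorem \ref{thm1}}

\begin{definition}
Let $p>1$ and $a>0$. A probability measure $R$ on $\mathcal C^N$ is \textit{$(p,a)$-moderate} if it is exchangeable, $R\ll Q$ and $\|dR/dQ\|_{L^p(Q)}\le e^{aN}$.
\end{definition}

We first show that $P_N$ is moderate. We then show that moderation implies the sharp rate; this second part holds for every $\delta$. We use Lemma \ref{lem_exp} and facts (E1)--(E3) from the appendix.

\subsection{The $L^p$ estimate}
Let $\delta<4$. For $p,r>1$ put $r'=r/(r-1)$ and $\beta=\frac14r'p(rp-1)$. As $p\downarrow1$ we have $\beta\downarrow r/4$. So we can fix $r$ and then $p$ close to $1$, and then $\delta'>\delta$ and $N_0$, such that
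\[
\frac14<\beta,\qquad \beta\,\frac N{N-1}\le\frac1{\delta'}\quad\text{for }N\ge N_0 .
\]
We have $\mathcal E_T\le\frac1N\sum_i\frac N{N-1}\sum_{j\ne i}\int_0^T|\xi^{ij}_s|^2ds$. Apply Jensen's inequality to the average over $i$, condition on $X^1$, and use Lemma \ref{lem_exp}:
\[
\E_Qe^{\beta\mathcal E_T}\le\E_Q\exp\Big(\frac1{\delta'}\sum_{j=2}^N\int_0^T|\xi^{1j}_s|^2ds\Big)\le e^{CN}.
\]
Since $\beta>1/4$, Novikov's criterion gives (\textit{i}). Next, write
\[
Z_T^p=\Big(e^{rpM_T-\frac12r^2p^2\langle M\rangle_T}\Big)^{1/r}\big(e^{\beta\mathcal E_T}\big)^{1/r'}.
\]
The expression in the first bracket has expectation at most $1$. By H\"older's inequality $\E_QZ_T^p\le e^{CN}$. Thus $P_N$ is $(p,a)$-moderate with generic $p$ and $a$.

\subsection{Truncation of conditional densities}
In Propositions \ref{prop_trunc}--\ref{prop_rate}, $K\in\mathbf F_\delta$ with any $\delta$, and $R$ is $(p,a)$-moderate. Constants may depend on $p$ and $a$, but not otherwise on $R$. We put $\delta'=\delta+1$.

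Let $H_k(t)$ be the relative entropy of $R$ with respect to $Q$ on $\F^k_t$, and put
\[
D_k=H_{k+1}-H_k,\qquad \nt{U}_t^2=\E_R\int_0^t|U_s|^2ds,\qquad
G_k(t)=\E_R\int_0^t\big|\E_R[\xi^{1,k+1}_s|\F^k_s]\big|^2ds .
\]
All these entropies are finite. Conditional expectations and densities are taken jointly measurable in $s$.

Let $\pi_s\in[0,\theta]$ be $\F^k_s$-measurable. Condition on $\F^k_t$, and apply (E1), (E2) and Lemma \ref{lem_exp} with $z=X^1$ and weight $\pi/\theta$. This gives
\begin{equation}
\label{cond}
\E_R\int_0^t\pi_s|K(X^1_s-X^{k+1}_s)|^2ds\le\theta\delta'D_k(t)+C\int_0^t\E_R\pi_s\,ds .
\end{equation}
The same holds with $\xi^{1,k+1}_s$ in place of $K(X^1_s-X^{k+1}_s)$.

\begin{proposition}
\label{prop_trunc}
For every $\gamma\in]0,1]$ there is $C=C_\gamma$ such that, for $1\le k\le N/2$ and $t\le T$,
\[
G_k(t)\le\gamma D_k(t)+C\int_0^tD_k(s)\,ds+Ce^{-N}.
\]
\end{proposition}

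\begin{proof}
Put $\theta=\gamma/(3\delta')$ and $q=p/(p-1)$. Fix $L\ge e^2$ so large that
\begin{equation}
\label{L}
(2L^{-\theta})^{1/(4q)}\le e^{-a-1}.
\end{equation}

1.~Let $g_s\rho_s$ be the conditional density under $R$ of $X^{k+1}_s$ given $\F^k_s$. Where the density of $R$ on $\F^k_s$ vanishes we put $g_s=1$, so that $g_s$ is defined $Q$-a.s. Let $\phi(g)=g\log g-g+1$ and $h_s=\int\phi(g_s)\rho_s$. By (E2), $\E_Rh_s\le D_k(s)$. We have
\[
\E_R[\xi^{1,k+1}_s|\F^k_s]=\int K(X^1_s-y)\,(g_s(y)-1)\rho_s(y)\,dy .
\]
We split this integral over $A_s=\{y\mid g_s(y)>L\}$ and its complement. The set $A_s$ is determined by $\F^k_s$, and $\int_{A_s}\rho_s\le1/L$.

On $[0,L]$ we have $(g-1)^2\le2L\phi(g)$. So, by \eqref{sigma}, the integral over the complement is at most $\sigma\sqrt{2Lh_s}$ in absolute value.

\smallskip

2.~For the integral over $A_s$, introduce
\[
\alpha_s=\frac1{N-k}\sum_{j>k}\one_{A_s}(X^j_s),\qquad V_s=\frac1{N-k}\sum_{j>k}|K(X^1_s-X^j_s)|^2 .
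\]
By exchangeability and the Cauchy--Schwarz inequality in $j$,
\begin{align*}
\int_{A_s}|K(X^1_s-\cdot)|\,g_s\rho_s
&=\E_R\Big[\frac1{N-k}\sum_{j>k}|K(X^1_s-X^j_s)|\one_{A_s}(X^j_s)\,\Big|\,\F^k_s\Big]\\
&\le\E_R\big[\sqrt{(\alpha_s\wedge\theta)V_s}\,\big|\,\F^k_s\big]+\E_R\big[\sqrt{V_s}\,\one_{\alpha_s>\theta}\,\big|\,\F^k_s\big].
\end{align*}
Put $\pi_s=\E_R[\alpha_s\wedge\theta|\F^k_s]$ and $\Xi=\int_0^TV_s\one_{\alpha_s>\theta}\,ds$. The conditional Cauchy--Schwarz inequality and step 1 yield
\[
G_k(t)\le6L\sigma^2\int_0^tD_k(s)\,ds+3\,\E_R\int_0^t\pi_sV_s\,ds+3\,\E_R\Xi .
\]
Since $\phi(g)\ge g$ for $g\ge e^2$, we have $\pi_s\le\int_{A_s}g_s\rho_s\le h_s$. Also $\pi_s\le\theta$. By exchangeability and \eqref{cond},
\[
3\,\E_R\int_0^t\pi_sV_s\,ds\le\gamma D_k(t)+C\int_0^tD_k(s)\,ds .
\]

3.~It remains to estimate $\E_R\Xi$. Under $Q$, given $\F^k_s$, the points $X^j_s$ with $j>k$ are independent with density $\rho_s$. We use
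\[
\one_{\alpha_s>\theta}\le L^{-\theta(N-k)}\prod_{j>k}L^{\one_{A_s}(X^j_s)} .
\]
Each factor of the product is at most $L$ and has conditional mean at most $2$. Hence
\[
\E_Q\Xi\le TL\sigma^2(2L^{-\theta})^{N-k}\le C(2L^{-\theta})^{N/2}.
\]
By Lemma \ref{lem_exp} and Minkowski's inequality, every moment of $\int_0^TV_s\,ds$ under $Q$ is bounded uniformly in $k$ and $N$. The same is then true of $\Xi$. By moderation and \eqref{L},
\[
\E_R\Xi\le e^{aN}\|\Xi\|_{L^q(Q)}\le e^{aN}\big(\E_Q\Xi\big)^{\frac1{2q}}\big(\E_Q\Xi^{2q-1}\big)^{\frac1{2q}}\le Ce^{-N}.\qedhere
\]
\end{proof}

\subsection{The energy estimate}

\begin{proposition}
\label{prop_energy}
There are $N_0$ and $C$ such that, for $N\ge N_0$, $2\le k\le N$ and $t\le T$,
\begin{equation}
\label{sum}
\nt{\xi^{12}+\dots+\xi^{1k}}_t^2\le(k-1)\Big(\frac12H_N(t)+C\int_0^tH_N(s)\,ds+C\Big).
\end{equation}
In particular,
\begin{equation}
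\label{energy}
\E_R\mathcal E_t\le H_N(t)+C\int_0^tH_N(s)\,ds+C .
\end{equation}
\end{proposition}

\begin{proof}
Put $v=\nt{\xi^{12}}_t^2$ and $\kappa=\E_R\int_0^t\xi^{12}_s\cdot\xi^{13}_s\,ds$. By \eqref{cond} with $k=1$ and $\pi=\theta=1$, and by (E2),
\begin{equation}
\label{v}
v\le\delta'D_1(t)+C\le\frac{\delta'}{N-1}H_N(t)+C .
\end{equation}
By exchangeability, the left-hand side of \eqref{sum} equals
\[
(k-1)v+(k-1)(k-2)\kappa\le(k-1)(v+N\kappa_+).
\]

To estimate $\kappa$, let $N\ge6$, $l=\lfloor N/2\rfloor$ and $S=\frac1{l-1}\sum_{j=2}^l\xi^{1j}$. Then $\nt S_t^2\le\kappa_++v/(l-1)$. Since $S_s$ is $\F^l_s$-measurable,
\[
\kappa=\E_R\int_0^tS_s\cdot\xi^{1,l+1}_s\,ds\le\frac12\nt S_t^2+\frac12G_l(t).
\]
So $\kappa_+\le G_l(t)+v/(l-1)$. As $N/(l-1)\le4$, we get
\[
v+N\kappa_+\le NG_l(t)+5v .
\]
By (E2), $ND_l\le2H_N$. Proposition \ref{prop_trunc} with $\gamma=1/8$ therefore gives
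\[
NG_l(t)\le\frac14H_N(t)+C\int_0^tH_N(s)\,ds+C .
\]
Together with \eqref{v}, this proves \eqref{sum} as soon as $5\delta'/(N-1)\le1/4$. Finally, $\E_R\mathcal E_t=N\nt{\eta^1}_t^2$, so \eqref{energy} follows from \eqref{sum} with $k=N$.
\end{proof}

\subsection{The hierarchy}

\begin{proposition}
\label{prop_rate}
Suppose in addition that $R=Z_\tau Q$ for a symmetric stopping time $\tau\le T$, and that
\begin{equation}
\label{tail}
\E_R\int_\tau^T|\eta^1_s|^2ds\le a_1N^{-2}.
\end{equation}
Then $H_k(T)\le Ck^2/N^2$ for $N\ge N_0$ and $1\le k\le N$, where $C$ depends also on $a_1$.
\end{proposition}

\begin{proof}
1.~Under $R$ the $i$-th particle has drift $b_s(X^i_s)+u^i_s$, where $u^i_s=\eta^i_s\one_{s\le\tau}$. By (E3) with $k=N$ we have $H_N(t)\le\frac14\E_R\mathcal E_t$. So \eqref{energy} and Gronwall's inequality give
\begin{equation}
\label{global}
H_N(T)\le C .
\end{equation}

2.~Let $k\le l=\lfloor N/2\rfloor$. By exchangeability,
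\[
\E_R[u^1_s|\F^k_s]=\frac1{N-1}\sum_{j=2}^k\xi^{1j}_s+\frac{N-k}{N-1}\E_R[\xi^{1,k+1}_s|\F^k_s]-\E_R[\eta^1_s\one_{s>\tau}|\F^k_s].
\]
The quantities $\nt{\,\cdot\,}_t^2$ of the three terms are at most $Ck/N^2$, $G_k(t)$ and $a_1/N^2$. For the first we used \eqref{sum} and \eqref{global}. Now (E3) and Proposition \ref{prop_trunc} with $\gamma=1/128$ give
\begin{equation}
\label{hier}
H_k(t)\le\frac k{128}D_k(t)+Ck\int_0^tD_k(s)\,ds+C\frac{k^2}{N^2},\qquad 1\le k\le l .
\end{equation}

3.~Fix an integer $1\le j\le l/2$. Put $\omega_k=(k+j)^{-4}$ and $\Phi=\sum_{k=1}^l\omega_kH_k$. For $k\ge1$,
\[
(k-1)\omega_{k-1}-k\omega_k\le k(\omega_{k-1}-\omega_k)\le4k(k+j-1)^{-5}\le64\,\omega_k .
\]
Summation by parts and \eqref{global} show that
\[
\sum_{k=1}^lk\omega_kD_k\le64\,\Phi+l\omega_lH_{l+1}\le64\,\Phi+CN^{-3}.
\]
Also $\sum_kk^2\omega_k\le1/j$. We multiply \eqref{hier} by $\omega_k$ and sum:
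\[
\Phi(t)\le\frac12\Phi(t)+C\int_0^t\Phi(s)\,ds+\frac C{jN^2}.
\]
Hence $\Phi(T)\le C/(jN^2)$. Since $H_k$ is non-decreasing in $k$, the terms with $j\le k\le2j$ give $\Phi(T)\ge j(3j)^{-4}H_j(T)$. Thus $H_j(T)\le Cj^2/N^2$. For $j>l/2$ this bound follows from \eqref{global}.
\end{proof}

Proposition \ref{prop_rate} with $\tau=T$ and $R=P_N$ gives assertion (\textit{ii}) of Theorem \ref{thm1}. \hfill\qed

\section{Proofs of Theorems \ref{thm2} and \ref{thm3}}

Both proofs compare $P_N$ with a system whose interaction is replaced by the mean field after a stopping time.

\begin{lemma}
\label{lem_stop}
Let $\tau\le T$ be a stopping time such that $\mathcal E_\tau$ is bounded, and let $\tilde P=Z_\tau Q$.

\smallskip

{\rm(a)} If $\tau=T$ outside an event $F$, then
\[
1-P_N(\mathcal C^N)\le\tilde P(F),\qquad \|P_N-\tilde P\|_\var\le2\tilde P(F).
\]

{\rm(b)} Let $\tilde P(A)=e^{-h}>0$ and $R=\tilde P(\,\cdot\,|A)$. Let $H_N(t)$ be the entropy of $R$ with respect to $Q$ on $\F^N_t$. Suppose that
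\begin{equation}
\label{hyp}
\E_R\mathcal E_{t\wedge\tau}\le H_N(t)+C_1\int_0^tH_N(s)\,ds+C_1,\qquad t\le T .
\end{equation}
Then
\[
\log\frac1{Q(A)}\le H_N(T)\le C(h+1),\qquad C=C(C_1,T).
\]
\end{lemma}

\begin{proof}
(a) By Novikov's criterion, $\tilde P$ is a probability measure. It coincides with $P_N$ outside $F$, and $P_N$ has mass at most $1$. Hence $P_N(F)\le\tilde P(F)$, and both claims follow.

(b) The entropy of $R$ with respect to $\tilde P$ on $\F^N_t$ is at most $h$. So
\[
H_N(t)\le h+\E_R\log Z_{t\wedge\tau}<\infty .
\]
The variable $Z_{t\wedge\tau}^2e^{-\mathcal E_{t\wedge\tau}/2}=\exp(2M_{t\wedge\tau}-2\langle M\rangle_{t\wedge\tau})$ has $Q$-mean $1$. By (E1),
\[
2\,\E_R\log Z_{t\wedge\tau}\le H_N(t)+\frac12\E_R\mathcal E_{t\wedge\tau}.
\]
Therefore $H_N(t)\le2h+\frac12\E_R\mathcal E_{t\wedge\tau}$. Now \eqref{hyp} and Gronwall's inequality give the upper bound. The lower bound holds because $R(A)=1$.
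\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
We may assume that $N$ is large, since the remaining cases are covered by enlarging $C$. Put
\[
\tau=\inf\{t\mid\mathcal E_t\ge N\}\wedge T,\qquad F=\{\mathcal E_T\ge N\},\qquad\tilde P=Z_\tau Q .
\]
Since $Z_\tau^2e^{-\mathcal E_\tau/2}$ has $Q$-mean $1$ and $\mathcal E_\tau\le N$, we have $\|Z_\tau\|_{L^2(Q)}\le e^{N/4}$.

Let $A$ be a symmetric event with $\tilde P(A)=e^{-h}$ and $h\le N$. Then $R=\tilde P(\,\cdot\,|A)$ is $(2,2)$-moderate, so it satisfies \eqref{energy}. By Lemma \ref{lem_stop}(b) and \eqref{energy} again,
\begin{equation}
\label{tilt}
\log\frac1{Q(A)}\le C(h+1),\qquad\E_R\mathcal E_T\le C(h+1).
\end{equation}

(\textit{i}) Either $\tilde P(F)<e^{-N}$, or \eqref{tilt} applies to $A=F$ and gives $N\le C(h+1)$. In both cases
\begin{equation}
\label{F}
\tilde P(F)\le Ce^{-cN}.
\end{equation}
It remains to apply Lemma \ref{lem_stop}(a).

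\smallskip

(\textit{ii}) We verify \eqref{tail} for $R=\tilde P$. Let $U=\int_0^T|\eta^1_s|^2ds$. By Jensen's inequality and Lemma \ref{lem_exp}, $\E_Qe^{U/(\delta+1)}\le C$. Hence, by \eqref{F},
\[
\E_{\tilde P}\int_\tau^T|\eta^1_s|^2ds\le\E_{\tilde P}[U\one_F]\le N^2\tilde P(F)+e^{N/4}\big(\E_Q[U^2\one_{U>N^2}]\big)^{1/2}\le CN^{-2}.
\]
Proposition \ref{prop_rate} gives $H(\tilde P^k|\mu^{\otimes k})\le Ck^2/N^2$. We conclude by Pinsker's inequality, Lemma \ref{lem_stop}(a) and \eqref{F}.

\smallskip

(\textit{iii}) Let $A$ be the event in question. It is symmetric, and $Q(A)\le2e^{-Nr^2/2}$ by Hoeffding's inequality. Either $\tilde P(A)<e^{-N}$, or \eqref{tilt} gives $\tilde P(A)\le CQ(A)^c$. Since $r\le2$, in both cases $\tilde P(A)\le Ce^{-cNr^2}$. We pass to $P_N$ by Lemma \ref{lem_stop}(a) and \eqref{F}. \hfill\qed

\subsection{Proof of Theorem \ref{thm3}}
Let $n=N-1$. Write $K=K'+K''$ with $K'=K\one_{|K|\le n^{1/4}}$. Correspondingly $\eta^i=\eta'^i+\eta''^i$, where each part is centred by the convolution of its own kernel with $\rho$. Put
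\[
\Theta^i=n|\eta'^i|^2\wedge\sqrt n,\qquad
\mathcal R=\frac2n\sum_i\Big(\big(n|\eta'^i|^2-\sqrt n\big)_++n|\eta''^i|^2\Big).
\]
Then
\begin{equation}
\label{split}
\sum_i|\eta^i|^2\le\frac2n\sum_i\Theta^i+\mathcal R .
\end{equation}

1.~Under $Q$, given $X^i_s$, the vector $n\eta'^i_s$ is a sum of $n$ independent centred vectors. They are bounded by $2n^{1/4}$ and have second moments at most $\sigma^2$. Bernstein's inequality, applied to each coordinate, gives
\[
Q\big(n|\eta'^i_s|^2>r\big)\le2d\exp\Big(-\frac r{2d(\sigma^2+1)}\Big),\qquad 0<r\le\sqrt n .
\]
So $\E_Qe^{c\Theta^i_s}\le C$. By (E1), for every probability measure $R\ll Q$,
\begin{equation}
\label{theta}
\E_R\Theta^i_s\le C(H_N(s)+1).
\end{equation}

Next, $\E_Q|n\eta'^i_s|^4\le3n^2\sigma^4+4n^{3/2}\sigma^2$, and $\E_Q\,n|\eta''^i_s|^2\le\|\rho_s\|_\infty\|K''\|_2^2$. Using $(x-\sqrt n)_+\le x^2/\sqrt n$, we obtain $\E_Q\mathcal R_s\le C\varepsilon_N$.

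\smallskip

2.~Put
\[
\tau=\inf\Big\{t\,\Big|\int_0^t\mathcal R_s\,ds\ge1\Big\}\wedge T,\qquad F=\Big\{\int_0^T\mathcal R_s\,ds\ge1\Big\},\qquad\tilde P=Z_\tau Q .
\]
By \eqref{split}, $\mathcal E_\tau\le1+4T\sqrt n$. By \eqref{split} and \eqref{theta}, condition \eqref{hyp} holds for every event $A$ with $\tilde P(A)>0$, with a generic $C_1$.

Since $Q(F)\le C\varepsilon_N$, Lemma \ref{lem_stop}(b) with $A=F$ gives $\tilde P(F)\le C\varepsilon_N^{\,c}$. With $A=\mathcal C^N$ it gives $H(\tilde P|Q)\le C$. As $\tilde P$ is exchangeable, (E2) yields $H(\tilde P^k|\mu^{\otimes k})\le Ck/N$. Pinsker's inequality and Lemma \ref{lem_stop}(a) end the proof. \hfill\qed

\appendix

\section{A one-particle estimate and facts about entropy}

The next lemma is the only place in the proofs where form-boundedness is used directly.

\begin{lemma}
\label{lem_exp}
Let $K\in\mathbf F_\delta$ and $\delta'>\delta$. There is a constant $C$, generic apart from its dependence on $\delta'$, such that for all Borel $z:[0,T]\to\mathbb R^d$ and $\pi:[0,T]\to[0,1]$,
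\[
\E\exp\Big(\frac1{\delta'}\int_0^T\pi_s|K(z_s-Y_s)|^2ds\Big)\le\exp\Big(C\int_0^T\pi_s\,ds\Big).
\]
The same holds with $K(z_s-Y_s)-b_s(z_s)$ in place of $K(z_s-Y_s)$.
\end{lemma}

\begin{proof}
The second claim follows from the first, applied with a slightly smaller $\delta'$, because $|K-b|^2\le(1+\epsilon)|K|^2+(1+\epsilon^{-1})\sigma^2$.

In the first claim we keep $b$ and $Y$ fixed. Since $|K|^2\le m^2+|K|^2\one_{|K|>m}$, we may assume that $K\in L^2$. By monotone convergence we may also assume that $K$ is bounded, provided that the constants do not depend on its supremum.

Put $U_s(y)=\pi_s|K(z_s-y)|^2/\delta'$. Let $\E_{s,y}$ refer to the diffusion with the bounded drift $b$ started at $y$ at time $s$, and set
\[
w_s(y)=\E_{s,y}\exp\Big(\int_s^TU_t(Y_t)\,dt\Big)-1 .
\]
We have $U\in L^2\cap L^\infty$. By the Feynman--Kac formula, $w$ is the solution in $L^2([0,T],W^{1,2})$ of
\[
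\partial_sw+\Delta w+b\cdot\nabla w+Uw=-U,\qquad w_T=0 .
\]
By form-boundedness,
\begin{equation}
\label{Uw}
\int U_s|w_s|\le\frac{\pi_s}{\delta'}\|K\|_2\,\|K(z_s-\cdot)w_s\|_2\le C\pi_s\|w_s\|_{W^{1,2}} .
\end{equation}
Testing the equation with $w$, we get
\[
-\frac12\frac d{ds}\|w\|_2^2+\Big(1-\frac\delta{\delta'}\Big)\|\nabla w\|_2^2\le\sigma\|\nabla w\|_2\|w\|_2+\frac{c(\delta)}{\delta'}\|w\|_2^2+C\pi_s\|w\|_{W^{1,2}} .
\]
Young's and Gronwall's inequalities give $\int_0^T\|w_s\|_{W^{1,2}}^2ds\le C\int_0^T\pi_s^2\,ds$. Finally, by the Markov property, the boundedness of $\rho$ and \eqref{Uw},
\begin{align*}
\E\exp\Big(\int_0^TU_s(Y_s)\,ds\Big)-1&=\int_0^T\!\!\int U_s(1+w_s)\rho_s\,dy\,ds\\
&\le C\int_0^T\pi_s\big(1+\|w_s\|_{W^{1,2}}\big)ds\le C\int_0^T\pi_s\,ds .\qedhere
\end{align*}
\end{proof}

We used the following standard facts; see \cite{La,Le} and \cite[Ch.\,7]{LS}.

\smallskip

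(E1) Let $\nu$, $\nu_0$ be probability measures, and let $\Psi$ be non-negative or $\nu$-integrable. Then
\[
\int\Psi\,d\nu\le H(\nu|\nu_0)+\log\int e^\Psi d\nu_0,\qquad\|\nu-\nu_0\|_\var^2\le2H(\nu|\nu_0).
\]
Relative entropy does not increase under measurable maps.

\smallskip

(E2) Let $R$ be exchangeable with $H(R|Q)<\infty$. By the chain rule, $D_k(t)$ is the $R$-mean of the entropy of the conditional law of $X^{k+1}|_{[0,t]}$ given $\F^k_t$, relative to the law of $Y|_{[0,t]}$. By exchangeability and convexity, $0\le D_k\le D_{k+1}$ for $k\ge0$, where $H_0=0$. Consequently,
\[
H_k\le H_{k+1},\qquad D_k\le\frac{H_N}{N-k},\qquad H_k\le\frac kNH_N .
\]

(E3) Suppose that under $R$ the initial law is $\rho_0^{\otimes N}$ and
\[
dX^i_s=(b_s(X^i_s)+u^i_s)\,ds+\sqrt2\,dB^i_s ,
\]
where the $u^i$ are progressively measurable and $\E_R\int_0^T|u^i_s|^2ds<\infty$. In their own filtration, the first $k$ particles solve the same system with $u^i_s$ replaced by $\E_R[u^i_s|\F^k_s]$. By Girsanov's theorem,
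\[
H_k(t)\le\frac14\sum_{i=1}^k\E_R\int_0^t\big|\E_R[u^i_s|\F^k_s]\big|^2ds .
\]

\begin{thebibliography}{99}

\bibitem{BDJ} D.\,Bresch, M.\,Duerinckx and P.-E.\,Jabin, A duality method for mean-field limits with singular interactions, arXiv:2402.04695.

\bibitem{BJW} D.\,Bresch, P.-E.\,Jabin and Z.\,Wang, Mean field limit and quantitative estimates with singular attractive kernels, \textit{Duke Math. J.} 172 (2023).

\bibitem{Ca} P.\,Cattiaux, Entropy on the path space and application to singular diffusions and mean-field models, preprint (2024).

\bibitem{CRS} A.\,Chodron de Courcel, M.\,Rosenzweig and S.\,Serfaty, The attractive log gas: stability, uniqueness, and propagation of chaos, arXiv:2311.14560.

\bibitem{DJ} M.\,Duerinckx and P.-E.\,Jabin, Correlation estimates for Brownian particles with singular interactions, preprint (2025).

\bibitem{F} C.\,Fefferman, The uncertainty principle, \textit{Bull. Amer. Math. Soc.} 9 (1983).

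\bibitem{FJ} N.\,Fournier and B.\,Jourdain, Stochastic particle approximation of the Keller--Segel equation and two-dimensional generalization of Bessel processes, \textit{Ann. Appl. Probab.} 27 (2017).

\bibitem{Ha} Y.\,Han, Entropic propagation of chaos for mean field diffusion with $L^p$ interactions via hierarchy, linear growth and fractional noise, arXiv:2205.02772.

\bibitem{HRZ} Z.\,Hao, M.\,R\"ockner and X.\,Zhang, Strong convergence of propagation of chaos for McKean--Vlasov SDEs with singular interactions, \textit{SIAM J. Math. Anal.} 56 (2024).

\bibitem{HR} E.\,Hess-Childs and K.\,Rowan, Higher-order propagation of chaos in $L^2$ for interacting diffusions, \textit{Probab. Math. Phys.} 6 (2025).

\bibitem{HHMT} J.\,Hoeksema, T.\,Holding, M.\,Maurelli and O.\,Tse, Large deviations for singularly interacting diffusions, \textit{Ann. Inst. H. Poincar\'e Probab. Statist.} 60 (2024).

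\bibitem{JW} P.-E.\,Jabin and Z.\,Wang, Quantitative estimates of propagation of chaos for stochastic systems with $W^{-1,\infty}$ kernels, \textit{Invent. Math.} 214 (2018).

\bibitem{Ki} D.\,Kinzebulatov, On particle systems and critical strengths of general singular interactions, arXiv:2402.17009.

\bibitem{KiS_feller} D.\,Kinzebulatov and Yu.\,A.\,Sem\"enov, Feller generators with singular drifts in the critical range, arXiv preprint (May 2024).

\bibitem{KiS_sharp} D.\,Kinzebulatov and Yu.\,A.\,Sem\"enov, Sharp solvability for singular SDEs, \textit{Electron. J. Probab.} 28 (2023).

\bibitem{KiV} D.\,Kinzebulatov and R.\,Vafadar, SDEs with critical general distributional drifts: sharp solvability and blow-ups, arXiv:2506.09244.

\bibitem{La} D.\,Lacker, Hierarchies, entropy, and quantitative propagation of chaos for mean field diffusions, \textit{Probab. Math. Phys.} 4 (2023).

\bibitem{Le} C.\,L\'eonard, Girsanov theory under a finite entropy condition, \textit{S\'eminaire de Probabilit\'es XLIV}, Springer, 2012.

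\bibitem{LS} R.\,S.\,Liptser and A.\,N.\,Shiryaev, \textit{Statistics of Random Processes I}, 2nd ed., Springer, 2001.

\bibitem{Ma} K.\,Marton, A simple proof of the blowing-up lemma, \textit{IEEE Trans. Inform. Theory} 32 (1986).

\bibitem{Sz} A.-S.\,Sznitman, Topics in propagation of chaos, \textit{Lecture Notes in Math.} 1464, Springer, 1991.

\bibitem{Ta} Y.\,Tardy, Existence, uniqueness, Feller property and Dirichlet form of the Keller--Segel particle system up to blow up, arXiv:2611.08207.

\bibitem{To} M.\,Toma\v sevi\'c, Propagation of chaos for stochastic particle systems with singular mean-field interaction of $L^q$--$L^p$ type, \textit{Electron. Commun. Probab.} 28 (2023).

\bibitem{W} S.\,Wang, Sharp local propagation of chaos for mean field particles with $W^{-1,\infty}$ kernels, arXiv:2403.13161.

\end{thebibliography}

\end{document}
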